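\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem*{theoremstar}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\A}{\mathcal A}

\title[Fluctuations of the oil and water model]{Fluctuations of the oil and water aggregation model in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the oil and water model, $n$ particles of each of two types start at the origin of $\Z^d$, and any site holding both types sends one particle of each to independent random neighbors. Candellero, Ganguly, Hoffman and Levine predicted from simulations that for $d\ge2$ the particles cover a ball with radius of order $n^{1/(d+2)}$. We study the fluctuations around this ball. In every dimension $d\ge2$, we prove that the boundary of the cluster stays within a power of $\log n$ of a deterministic sphere, and that its outer and inner radii differ by at least a constant times $\log n$. In dimensions $2$ and $3$, we also prove that the fluctuations of the odometer converge to an explicit Gaussian field. This gives a central limit theorem for the total number of firings.
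\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Internal aggregation}

In an internal aggregation model, many particles are released from one site and wander until a local rule stops them. The best understood example is \emph{internal DLA}, in which each particle stops at the first free site it finds. Lawler, Bramson and Griffeath \cite{LBG} proved in 1992 that its cluster is asymptotically a Euclidean ball. The size of the error was a separate problem, which took twenty more years. Asselah and Gaudilli\`ere \cite{AG1,AG2} and Jerison, Levine and Sheffield \cite{JLS1,JLS2} showed that for a cluster of radius $r$, the error is $O(\log r)$ in dimension $2$ and $O(\sqrt{\log r})$ in higher dimensions. The averaged fluctuations have a Gaussian limit \cite{JLS3}. Gaussian limits were recently found for internal DLA on cylinders \cite{BSY} and for a stochastic sandpile on $\Z$ \cite{BKU}. All these models have a single type of particle.

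\subsection{The oil and water model}

Bond and Levine \cite{BL} proposed the following model as an example of an abelian network with two types of particles. Place $n$ oil particles and $n$ water particles at the origin of $\Z^d$. A site holding at least one particle of each type may \emph{fire}: it sends one oil and one water to two neighbors, chosen uniformly and independently. The process ends when no site can fire. The \emph{odometer} $u(x)=u_n(x)$ is the number of times $x$ has fired, and its law does not depend on the order of the firings. The \emph{cluster} is the set $\{u>0\}$, and $\tau_n=\sum_xu(x)$ is the total number of firings.

Candellero, Ganguly, Hoffman and Levine \cite{CGHL} studied the model on $\Z$ and found the order of magnitude of the odometer.

\begin{theoremstar}[Theorem 1.1 of \cite{CGHL}]
For $d=1$, there are $c,C,\varepsilon>0$ such that for large $n$, each of the events $\{\max_xu(x)>Cn^{4/3}\}$ and $\{\min_{|x|\le cn^{1/3}}u(x)<cn^{4/3}\}$ has probability less than $e^{-n^\varepsilon}$.
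\end{theoremstar}

They also identified the one-dimensional scaling limit under the assumption that it exists. For $d\ge2$, they reported simulations suggesting a ball with radius of order $n^{1/(d+2)}$, and they pointed out the gap with internal DLA, whose fluctuations are understood in all dimensions. Candellero, Stauffer and Taggi \cite{CST} later proved that the model on an infinite vertex-transitive graph fixates at every density. We know of no published bound on the fluctuations of the cluster for $d\ge2$. These fluctuations are the subject of this paper, and we assume $d\ge2$ throughout.

\subsection{The limit profile}

We set
\[
p=\frac1{2d},\qquad \kappa=\sqrt{\frac{1-p}{\pi}},\qquad r=n^{1/(d+2)}.
\]
If the neighbors of a site each fire $h$ times, the numbers of oils and waters it receives differ by about $2\kappa\sqrt h$ on average, and these unmatched particles stay there. As in \cite{CGHL}, this suggests that $u(x)$ is close to $r^4w(x/r)$, where
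\begin{equation}\label{eq:pde}
p\nabla^2w+\delta_0=\kappa\sqrt w\qquad\text{on }\R^d
\end{equation}
and $\nabla^2$ is the usual Laplacian. Equations of this kind have compactly supported solutions \cite{BBC}. In Lemma \ref{lem:w} we construct a radial solution $w$ and a number $a=a(d)>0$ such that $w(x)>0$ exactly when $|x|<a$. Near the sphere of radius $a$, $w(x)$ is of order $(a-|x|)_+^4$.

\subsection{Results}

We say that an event holds \emph{with overwhelming probability} (w.o.p.) if for every $K$, its probability is at least $1-n^{-K}$ when $n$ is large. The inner and outer radii of the cluster are
\[
R_n^-=\min\{|x|:u(x)=0\},\qquad R_n^+=\max\{|x|:u(x)>0\}.
\]

\begin{theorem}\label{thm:shape}
For every $d\ge2$ there are $c,C>0$ such that w.o.p.
\[
|R_n^\pm-a\,n^{1/(d+2)}|\le(\log n)^C\qquad\text{and}\qquad R_n^+-R_n^-\ge c\log n.
\]
\end{theorem}

The predicted limit shape is a consequence, but the point of the theorem is the size of the error. As for internal DLA, it is polylogarithmic. For $d\ge3$, the lower bound shows that it is nevertheless of larger order than for internal DLA. The upper bound comes from an estimate on the odometer whose precision improves near the boundary.

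\begin{theorem}\label{thm:odo}
For every $d\ge2$ there is $C>0$ such that for every $\varepsilon>0$, w.o.p.
\[
|u(x)-r^4w(x/r)|\le(\log n)^C\big(1+(ar-|x|)_+\big)^3\qquad\text{for all }|x|\ge\varepsilon r.
\]
\end{theorem}

In dimensions $2$ and $3$ we can identify the law of the fluctuations. For $\psi\in C^\infty(\R^d)$, let $\varphi_\psi$ be the solution (see Lemma \ref{lem:phi}) of
\begin{equation}\label{eq:adj}
\Big(\frac{\kappa}{2\sqrt w}-p\nabla^2\Big)\varphi_\psi=\psi\quad\text{in }\{|x|<a\},\qquad\varphi_\psi=0\quad\text{on }\{|x|\ge a\}.
\end{equation}
Let $\gamma(t)=\frac2\pi(\sqrt{1-t^2}+t\arcsin t-1)$. This is the covariance of the absolute values of two standard Gaussian variables with correlation $t$. Set
\begin{equation}\label{eq:sigma}
\sigma^2=\frac{1-p}2\left[\gamma(1)+2d\,\gamma\Big(\frac{p^2}{1-p}\Big)+2d(d-1)\,\gamma\Big(\frac{2p^2}{1-p}\Big)\right]>0.
\end{equation}

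\begin{theorem}\label{thm:clt}
Let $d\in\{2,3\}$. For every $\psi\in C^\infty(\R^d)$,
\[
\frac1{r^{4+d/2}}\Big(\sum_{x\in\Z^d}\psi(x/r)u(x)-r^{4+d}\int\psi w\Big)
\]
converges in distribution to $\mathcal N(0,\sigma^2\int\varphi_\psi^2w)$ as $n\to\infty$.
\end{theorem}

By linearity, the convergence holds jointly for finitely many test functions. The limit field is the solution of the linear equation \eqref{eq:adj} with right-hand side $\sigma\sqrt w$ times a white noise. Taking $\psi=1$ gives the following.

\begin{corollary}
For $d=2$, $n^{-5/4}(\tau_n-n^{3/2}\int w)$ converges in distribution to $\mathcal N(0,\sigma^2\int\varphi_1^2w)$. For $d=3$, the same holds for $n^{-11/10}(\tau_n-n^{7/5}\int w)$.
\end{corollary}

\begin{remark}
For $d=2$, Theorem \ref{thm:clt} shows that the error $r^3$ in Theorem \ref{thm:odo} is optimal in the bulk, up to the logarithmic factor. We do not determine the best exponent $C$ in Theorem \ref{thm:shape}, and we prove no central limit theorem for $d\ge4$.
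\end{remark}

\subsection{Proof ideas}

Our plan is the one Mar\^ech\'e \cite{M} used, building on T\'oth and Vet\H{o} \cite{TV}, for the local times of the self-repelling random walk with directed edges. There, the local times obey an exact recursion driven by one stack of random variables per site, and each stack is read at a height given by the local times themselves. These values are coupled with independent variables wherever the heights are large, which yields a deterministic profile with Gaussian fluctuations. The window in which the heights are small is shown separately to be short. Summing the fluctuations then gives those of the total time.

The odometer also obeys an exact equation driven by stacks, $\Delta u(y)=H_y(u)$ for $y\ne0$. Two features of \cite{M} are missing. The equation is not a recursion, so the height at which a stack is read depends on that stack. Moreover, the stacks do not mix: changing the height by $t$ changes $H_y$ by about $\sqrt t$.

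We therefore build the coupling one scale at a time. The equation forces $u$ to be close to an affine function on each small cube. There are only polynomially many affine functions to consider, and for each fixed one the variables $H_y$ are finitely dependent. Passing from each cube to its dyadic parent is a chaining argument in the sense of Dudley \cite{D}. It shows that at distance $s$ from the boundary, $H_y(u)$ averages to $\kappa\sqrt u$ with relative error $1/s$, up to logarithms. Each of the $O(\log n)$ dyadic ranges of $s$ then moves the boundary by a polylogarithmic amount. To prove this, we use that the power $3/4$ of the profile is a borderline supersolution of the linearized equation.

For Theorem \ref{thm:clt} the coupling must be more precise. Theorem \ref{thm:odo} improves the affine approximation, so the chaining can be stopped at an intermediate scale. Below that scale we use that the sign of the excess of oil over water changes at few sites. At the other sites, the error is a martingale along the sequence of firings.

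\subsection{Organization of the paper}

Section \ref{sec:profile} collects the properties of the profile. Section \ref{sec:coupling} constructs the coupling. Theorems \ref{thm:shape} and \ref{thm:odo} are proved in Section \ref{sec:shape}, and Theorem \ref{thm:clt} in Section \ref{sec:clt}.

In what follows, $n$ is large and $\Lambda=\log n$. We write $X\lesssim Y$ for $X\le CY$, $X\asymp Y$ for $X\lesssim Y\lesssim X$, and $X\preceq Y$ for $X\le\Lambda^CY$. Constants depend only on $d$, and in Section \ref{sec:clt} on $\psi$. We set $Pf(x)=p\sum_{y\sim x}f(y)$ and $\Delta f=Pf-f$. For an integer $\ell\ge1$, $Q(z,\ell)=\{y\in\Z^d:|y-z|_\infty\le\ell\}$. A dyadic cube of side $k=2^j$ is a translate of $\{0,\dots,k-1\}^d$ by an element of $k\Z^d$. For $R\subset\Z^d$, $R^+$ consists of the sites of $R$ and their neighbors.

\section{The deterministic profile}\label{sec:profile}

We first recall some potential theory from \cite{LL}. Let $\Gamma$ be the Green function of the simple random walk if $d\ge3$, and minus its potential kernel if $d=2$, so that $\Delta\Gamma=-\delta_0$. There is a radial solution $\Gamma_c$ of $p\nabla^2\Gamma_c=-\delta_0$ such that
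\begin{equation}\label{eq:Gamma}
\Gamma(x)=\Gamma_c(x)+O(|x|^{-d})
\end{equation}
(Theorems 4.3.1 and 4.4.4 of \cite{LL}). By reflection, $\Gamma(x+e_i)<\Gamma(x)$ when $x_i\ge0$. With \eqref{eq:Gamma}, this gives
\begin{equation}\label{eq:gradGamma}
\max_{y\sim x}|\Gamma(y)-\Gamma(x)|\asymp(1+|x|)^{1-d}.
\end{equation}
For any function $F$ and any $y\sim z$, we have the interior estimate
\begin{equation}\label{eq:grad}
|F(y)-F(z)|\lesssim\ell^{-1}\max_{Q(z,\ell+1)}|F|+\ell\max_{Q(z,\ell)}|\Delta F|.
\end{equation}
For harmonic $F$ this is Theorem 6.3.8 of \cite{LL}. The general case follows by adding to $F$ the convolution of $\one_{Q(z,\ell)}\Delta F$ with $\Gamma-\Gamma(\ell e_1)$. Finally, for $\lambda\in\{0,\ell^{-2}\}$ and $\ell\le n^4$, let $g^\lambda_{z,\ell}$ be the Green function of $\lambda-\Delta$ in $Q(z,\ell)$ with zero boundary values. Then
\begin{equation}\label{eq:green}
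0\le g^\lambda_{z,\ell}(z',y)\lesssim\Lambda(1+|y-z'|)^{2-d},\qquad\sum_yg^\lambda_{z,\ell}(z',y)\lesssim\ell^2\lesssim\sum_yg^\lambda_{z,\ell}(z,y).
\end{equation}

\subsection{The continuous profile}

We identify a radial function with a function of $t=|x|$.

\begin{lemma}\label{lem:w}
There are $a>0$ and a radial solution $w$ of \eqref{eq:pde}, smooth and positive for $0<t<a$ and zero for $t\ge a$, with the following properties.
\begin{enumerate}
\item[(i)] For fixed $\varepsilon>0$ and $\varepsilon\le t<a$, we have $w\asymp(a-t)^4$, $-w'\asymp(a-t)^3$, and $|w^{(k)}|\lesssim(a-t)^{4-k}$ for $k\le4$, with constants depending on $\varepsilon$.
\item[(ii)] For $t\le a/2$, we have $w\asymp t^{2-d}$ if $d\ge3$, and $w\asymp\log(a/t)$ if $d=2$. Moreover $|w^{(k)}|\lesssim t^{-k}w$ for $k\le2$, and $|(w-\Gamma_c)^{(k)}|\lesssim t^{2-k}\sqrt w$ for $1\le k\le4$.
\item[(iii)] For $0<t<a$, we have $p(w')^2\ge\frac43\kappa w^{3/2}$.
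\end{enumerate}
\end{lemma}

\begin{proof}
We integrate the radial equation inwards from $t=1$. Consider the monotone operator
\[
Tf(t)=\frac\kappa p\int_t^1\sqrt{f(s)}\int_t^s(s/q)^{d-1}\,dq\,ds,\qquad0<t\le1.
\]
Let $f_-(t)=(\kappa/12p)^2(1-t)^4$ and $f_+(t)=t^{2-2d}f_-(t)$. The inner integral lies between $s-t$ and $(s-t)(s/t)^{d-1}$, so $Tf_-\ge f_-$ and $Tf_+\le f_+$. The iterates of $f_-$ increase to a fixed point $f$ between $f_-$ and $f_+$, and $\int_0^1t^{d-1}\sqrt f\,dt<\infty$. Set $w(t)=a^4f(t/a)$ for $t\le a$, with $a$ chosen so that $\int_{\R^d}\kappa\sqrt w=1$. Then
\[
-t^{d-1}w'(t)=\frac\kappa p\int_t^as^{d-1}\sqrt{w(s)}\,ds,\qquad pw''+\frac{p(d-1)}tw'=\kappa\sqrt w,
\]
and \eqref{eq:pde} holds. The first identity gives the order of $w'$ in both ranges, hence the order of $w$ in (ii). It also gives
\[
t^{d-1}(w-\Gamma_c)'(t)=\frac\kappa p\int_0^ts^{d-1}\sqrt{w(s)}\,ds\lesssim t^d\sqrt{w(t)}\qquad(t\le a/2).
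\]
The other bounds in (i) and (ii) follow by differentiating the radial equations for $w$ and $w-\Gamma_c$ at most twice. For (iii), the function $\frac p2(w')^2-\frac23\kappa w^{3/2}$ has derivative $-p(d-1)(w')^2/t\le0$ and vanishes at $a$.
\end{proof}

\subsection{The profile on the lattice}

Let $W(x)=r^4w(x/r)$, so that $p\nabla^2W+n\delta_0=\kappa\sqrt W$. Near the origin, we replace the singular part of $W$ by its lattice version. Fix a smooth $\chi:\R^d\to[0,1]$ equal to $1$ for $|x|\le a/4$ and to $0$ for $|x|\ge a/2$. Let $\widetilde W=W-n\Gamma_c$, with the convention $\widetilde W(0)=\widetilde W(e_1)$. On $\Z^d$, define
\[
U(x)=W(x)+n\chi(x/r)\big(\Gamma(x)-\Gamma_c(x)\big)\quad(x\neq0),\qquad U(0)=n\Gamma(0)+\widetilde W(0).
\]
Thus $U=n\Gamma+\widetilde W$ for $|x|\le ar/4$, and $U=W$ for $|x|\ge ar/2$. The natural length scale at $x$ is
\[
\rho(x)=1+\min\big(|x|,(ar-|x|)_+\big).
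\]
By Lemma \ref{lem:w} and \eqref{eq:Gamma},
\begin{equation}\label{eq:Usize}
\begin{gathered}
1+U\asymp\rho^4\quad\text{if }|x|\ge ar/4,\qquad U\asymp r^4w(\rho/r)\quad\text{if }|x|\le ar/2,\\
|U-W|\lesssim n|x|^{-d}\lesssim W|x|^{-2}\quad\text{if }0<|x|\le ar/2.
\end{gathered}
\end{equation}
For bounded $x$, the lower bound on $U$ uses that $\Gamma>0$ and $\widetilde W=o(n)$ if $d\ge3$, and that $W\asymp n\Lambda$ if $d=2$. In particular, $\rho^4\lesssim1+U\lesssim n\Lambda$ everywhere. Another consequence is that there is $c_0>0$ such that for all $x$ and all $M\ge1$,
\begin{equation}\label{eq:slow}
U(y)+M\asymp U(x)+M\quad\text{if }|y-x|_\infty\le1+c_0\min\big(|x|,(U(x)+M)^{1/4}\big).
\end{equation}

\begin{lemma}\label{lem:U}
The function $e=\Delta U+n\delta_0-\kappa\sqrt U$ satisfies $|e|\lesssim\rho^{-2}\sqrt{1+U}$.
\end{lemma}

\begin{proof}
If $|x|\le ar/4-1$, then $\Delta U+n\delta_0=\Delta\widetilde W$. For $|x|\ge2$, Taylor's formula and Lemma \ref{lem:w}(ii) show that this equals $\kappa\sqrt W+O(\sqrt W|x|^{-2})$, and \eqref{eq:Usize} allows us to replace $W$ by $U$. For $|x|<2$, the bound on $\widetilde W'$ gives $\Delta\widetilde W=O(\sqrt U)$.

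If $|x|>ar/4-1$, then $W$ has bounded fourth derivatives near $x$, so $\Delta W=\kappa\sqrt W+O(1)$. At distances of order $r$ from the origin, $\Gamma-\Gamma_c$ is $O(r^{-d})$ and its discrete Laplacian is $O(r^{-d-2})$. By \eqref{eq:grad}, its differences are $O(r^{-d-1})$. Hence $\Delta(U-W)=O(nr^{-d-2})=O(1)$. Also $\sqrt U-\sqrt W=O(1)$.
\end{proof}

The next lemma provides the barriers. We fix $\beta=\frac34-\frac1\Lambda$, and note that $U^\beta\asymp U^{3/4}$ when $U\ge1$.

\begin{lemma}\label{lem:beta}
At every site where $U\ge\Lambda^8$,
\[
\frac\kappa2U^{\beta-1/2}-\Delta(U^\beta)\gtrsim\frac{U^{3/4}}{\Lambda^2\rho^2}.
\]
Moreover, $|\Delta(U^\beta)|\lesssim(1+U)^{1/4}$ for $|x|\ge ar/2$.
\end{lemma}

\begin{proof}
The gain comes from the concavity of $t\mapsto t^\beta$. Let $D(x)=p\sum_{y\sim x}(U(y)-U(x))^2$.

First suppose $|x|\le\varepsilon r$, where $\varepsilon$ is a small constant. The values of $U$ at neighboring sites are comparable, and $\Delta U\lesssim\sqrt U$. Thus
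\[
\Delta(U^\beta)\le CU^{\beta-1/2}-cU^{\beta-2}D.
\]
The differences of $\widetilde W$ are $O(\rho\sqrt U)$. With $t=\rho/r$, we have
\[
\frac{\rho\sqrt U}{n\rho^{1-d}}\asymp t^d\sqrt{w(t)},\qquad\frac{(n\rho^{1-d})^2}{U^{3/2}}\asymp t^{2-2d}w(t)^{-3/2}.
\]
As $t\to0$, the first ratio tends to $0$ and the second to $\infty$. For small $\varepsilon$, \eqref{eq:gradGamma} therefore gives $D\gtrsim(n\rho^{1-d})^2\gtrsim U^2/(\Lambda\rho)^2$ and $-\Delta(U^\beta)\gtrsim U^{\beta-2}D$. This is the claim.

Now fix this $\varepsilon$, and suppose that $|x|>\varepsilon r$ and that $\rho(x)$ exceeds a large constant. Here $U\asymp\rho^4$. Lemmas \ref{lem:w}(i) and \ref{lem:U} and \eqref{eq:Usize} give $D=2p|\nabla W|^2(1+O(1/\rho))$ and $\Delta U=\kappa\sqrt U(1+O(1/\rho))$. By Taylor's formula,
\[
\Delta(U^\beta)=\beta\kappa U^{\beta-1/2}-\beta(1-\beta)U^{\beta-2}p|\nabla W|^2+O(U^{\beta-1/2}/\rho).
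\]
This proves the last assertion of the lemma, which is trivial when $\rho$ is bounded. By Lemma \ref{lem:w}(iii), it also gives
\[
\Delta(U^\beta)\le\kappa U^{\beta-1/2}\Big(\frac{\beta(4\beta-1)}3+\frac C\rho\Big).
\]
We have $\beta(4\beta-1)/3\le\frac12-\frac1\Lambda$, and $\rho\gtrsim\Lambda^2$ if $U\ge\Lambda^8$. The left-hand side in the lemma is thus at least $cU^{1/4}/\Lambda\asymp U^{3/4}/(\Lambda\rho^2)$.
\end{proof}

\section{Coupling of the stacks with finitely dependent variables}\label{sec:coupling}

\subsection{The equation for the odometer}

We use the construction of \cite{CGHL}. Each site $x$ carries a stack of instructions $(X^x_k,Y^x_k)_{k\ge1}$, where all the variables are independent and uniform among the neighbors of $x$. The $k$-th firing of $x$ sends an oil to $X_k^x$ and a water to $Y^x_k$. Sites fire one at a time, and we always choose the first available site in lexicographic order.

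For $f:\Z^d\to\{0,1,2,\dots\}$, let
\begin{align*}
N_y(f)&=\sum_{x\sim y}\sum_{k\le f(x)}\big(\one_{\{X^x_k=y\}}-\one_{\{Y^x_k=y\}}\big),\\
\xi_y(f)&=\sum_{x\sim y}\sum_{k\le f(x)}\big(\tfrac12\one_{\{X^x_k=y\}}+\tfrac12\one_{\{Y^x_k=y\}}-p\big),
\end{align*}
and $H_y(f)=\frac12|N_y(f)|-\xi_y(f)$. When the process has ended, $u(y)$ is the smaller of the total numbers of oils and of waters that $y$ has received, counting the initial ones. Therefore
\begin{equation}\label{eq:main}
\Delta u(y)+n\delta_0(y)=H_y(u).
\end{equation}

For deterministic $f$, set $m_y(f)=\E H_y(f)$ and $Z_y(f)=H_y(f)-m_y(f)$. For random $f$, $m_y(f)$ means this deterministic function evaluated at $f$. For deterministic $f$, the variable $N_y(f)$ is a sum of $2dPf(y)$ independent centered variables of variance $2p(1-p)$. The $L^1$ form of the Berry--Esseen theorem gives
\begin{equation}\label{eq:mean}
m_y(f)=\kappa\sqrt{Pf(y)}+O(1).
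\end{equation}
Our aim in this section is to bound averages of
\[
E_y=H_y(u)-\kappa\sqrt{u(y)}.
\]

We will use the following form of the Azuma--Hoeffding inequality. Let $(M_t)$ be a martingale with $M_0=0$, whose increments are bounded in absolute value by predictable variables $b_t$. For any $\lambda>0$, with probability at least $1-e^{-\Lambda^2}$,
\begin{equation}\label{eq:azuma}
M_t\le\frac\lambda2\sum_{i\le t}b_i^2+\frac{\Lambda^2}\lambda\qquad\text{for all }t.
\end{equation}

We also need the evolution of the number $\pi_t(y)$ of pairs at $y$ after $t$ firings, that is, of the smaller of the numbers of oils and waters there. This computation goes back to \cite{CGHL,CST}. When $x$ fires, $\pi_t(x)$ decreases by one. A neighbor gains a pair with probability $p$ if its numbers of oils and waters differ, and with probability $p^2$ if they are equal. Hence, if $x$ is the next site to fire, the conditional mean of the increment of $\sum_y\phi(y)\pi_t(y)$ is
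\begin{equation}\label{eq:drift}
\Delta\phi(x)-p(1-p)\sum_{y\sim x}\phi(y)\one_{\{y\text{ holds as many oils as waters}\}}.
\end{equation}

\begin{lemma}\label{lem:apriori}
The process ends almost surely. W.o.p., $\tau_n\le n^3$ and $\max u\le n\Lambda^4$.
\end{lemma}

\begin{proof}
Consider the sum over all sites of the squared difference between the numbers of oils and waters. It lies in $[0,2n^2]$, and each firing increases it by $2(1-p)\ge1$ on average. From any configuration, the expected number of remaining firings is thus at most $2n^2$. Iterating Markov's inequality gives $\mathbb P(\tau_n>4n^2k)\le2^{-k}$.

Now fix $x\in Q(0,n^3)$ and let $\phi=g^0_{0,n^4}(x,\cdot)$. By \eqref{eq:drift}, during the first $n^3$ firings, the sum of $\sum\phi\pi_t$ and of the number of firings at $x$ is a supermartingale. Moreover $0\le\sum\phi\pi_t\le Cn\Lambda$. At any stopping time, the expected number of further firings at $x$ up to time $n^3$ is therefore at most $Cn\Lambda$. Iterating Markov's inequality $\lceil\Lambda^2\rceil$ times and summing over $x$ ends the proof.
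\end{proof}

\subsection{Stacks read at prescribed heights}

Let $\A$ be the set of functions $\lfloor\alpha_+\rfloor$ and $\lfloor(U+\alpha)_+\rfloor$, where $\alpha$ is affine with coefficients in $n^{-10}\Z\cap[-n^{10},n^{10}]$. It contains $0$ and $\lfloor U\rfloor$, and its size is polynomial in $n$. Suppose that $R\subset Q(0,n^4)$ is a cube, that $t\le n^3$, and that $u$ or $u-U$ is within $t$ of an affine function on $R^+$. On the event of Lemma \ref{lem:apriori}, rounding the coefficients shows that $u$ is within $t+2$ of an element of $\A$ on $R^+$.

\begin{lemma}\label{lem:conc}
Let $\Phi$ be a deterministic set of at most $n^C$ real functions on $\Z^d$. The following hold w.o.p.
\begin{enumerate}
\item[(i)] For all $y\in Q(0,n^4)$ and all $f,f'$ bounded by $n^4$ at the neighbors of $y$,
\[
|F_y(f)-F_y(f')|\lesssim\Lambda\max_{x\sim y}|f(x)-f'(x)|^{1/2},\qquad F\in\{N,\xi,H,Z\}.
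\]
\item[(ii)] For all $\phi\in\Phi$, all cubes $R\subset Q(0,n^4)$ and all $f,f'\in\A$,
\[
\Big|\sum_{y\in R}\phi(y)\big(Z_y(f)-Z_y(f')\big)\Big|\le\Lambda\|\phi\|_{\ell^2(R)}\max_{R^+}|f-f'|^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $|f-f'|\le t$ at the neighbors of $y$. The differences of $N_y$ and of $\xi_y$ are each made of $2d$ sums of at most $t$ consecutive independent, centered and bounded terms. There are polynomially many such sums, so Hoeffding's inequality gives (i) for $N$, $\xi$ and $H$. The second moments of these sums give $|m_y(f)-m_y(f')|\lesssim\sqrt t$, whence (i) for $Z$.

For fixed $f,f'$, the same decomposition shows that $Z_y(f)-Z_y(f')$ is centered and sub-Gaussian with variance parameter $Ct$. It depends only on the stacks at the neighbors of $y$. These variables are thus independent within each of the $3^d$ classes of $\Z^d$ modulo $3\Z^d$. The inequality in (ii) fails with probability at most $Ce^{-c\Lambda^2}$, and we take a union bound.
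\end{proof}

Since (ii) holds for all $f,f'$ at once, we may apply it to functions chosen according to $u$. From now on we work on the events of Lemmas \ref{lem:apriori} and \ref{lem:conc}. We include in $\Phi$ all the functions $g^\lambda_{z,\ell}(z',\cdot)$ with $Q(z,\ell)\subset Q(0,n^4)$ and $z'\in Q(z,\ell)$.

\subsection{Stacks read at the odometer}

The following deterministic lemma is a lattice version of a classical argument of Campanato \cite{Ca}.

\begin{lemma}\label{lem:affine}
Let $s\le n$ be a positive integer and let $b$ be a non-increasing function. Suppose that $|F|\le h$ on $Q(x,10s)$, and that
\[
\Big|\sum_yg^0_{z,\ell}(z',y)\Delta F(y)\Big|\le\ell^2b(\ell)\quad\text{whenever }z'\in Q(z,\ell)\subset Q(x,9s).
\]
Then for $z\in Q(x,s)$ and $1\le k\le s$, $F$ is within $Ck^2(\Lambda b(k)+h/s^2)$ of an affine function on $Q(z,k)$.
\end{lemma}

\begin{proof}
Choose $J\ge2$ with $4s\le2^Jk<8s$. For $2\le j\le J$, let $F_j$ be harmonic in $Q(z,2^jk)$ and equal to $F$ outside this cube. By assumption, $|F-F_j|\le4^jk^2b(k)$. The function $F_j-F_{j+1}$ is harmonic in $Q(z,2^jk)$. Applying \eqref{eq:grad} twice, we find that its second differences on $Q(z,k)$ are $O(b(k))$. Those of $F_J$ are $O(h/s^2)$. So the second differences of $F_2$ on $Q(z,k)$ are $O(\Lambda b(k)+h/s^2)$, and we approximate $F_2$ by its discrete Taylor polynomial of degree one at $z$.
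\end{proof}

We call $(x,s,h)$ \emph{regular} if $x\in Q(0,n^3)$, $s$ is a positive integer, $s^4\le h\le n^2$, the cube $Q(x,10s)$ does not contain the origin, and $u\le h$ on this cube.

\begin{proposition}\label{prop:noise}
W.o.p., for all regular $(x,s,h)$, all $z'\in Q(z,\ell)\subset Q(x,s)$ and $\lambda\in\{0,\ell^{-2}\}$,
\[
\Big|\sum_yg^\lambda_{z,\ell}(z',y)E_y\Big|\preceq\sqrt h\Big(\ell^{(2-d/2)_+}+\frac{\ell^2}s\Big).
\]
\end{proposition}

\begin{proof}
We replace $u$ by its affine approximations on larger and larger cubes. Write $\phi=g^\lambda_{z,\ell}(z',\cdot)$. By \eqref{eq:main} and Lemma \ref{lem:conc}(i) with $f'=0$, we have $|\Delta u|\lesssim\Lambda\sqrt h$ on $Q(x,9s)$. Then \eqref{eq:mean} gives
\[
|E_y-Z_y(u)|\lesssim1+|\Delta u(y)|^{1/2}\preceq h^{1/4}\le\sqrt h/s.
\]
As $\sum\phi\lesssim\ell^2$, it suffices to bound $\sum\phi(y)Z_y(u)$.

Apply Lemma \ref{lem:affine} to $u$ with $b=C\Lambda\sqrt h\le C\Lambda h/s^2$. For each dyadic cube $R$ of side $k\le\ell$ that meets $Q(z,\ell)$, we obtain $f_R\in\A$ with
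\[
\max_{R^+}|u-f_R|\preceq k^2h/s^2.
\]
Let $k_0$ be the largest power of $2$ not exceeding $\ell$, and let $\hat R$ denote the dyadic parent of $R$. If $R_k$ is the dyadic cube of side $k$ containing $y$, then
\begin{equation}\label{eq:chain}
Z_y(u)=Z_y(f_{R_{k_0}})+\sum_{k<k_0}\big(Z_y(f_{R_k})-Z_y(f_{\hat R_k})\big)+\big(Z_y(u)-Z_y(f_{R_1})\big),
\end{equation}
where $k$ runs over powers of $2$. We multiply by $\phi(y)$ and sum over $y$.

For the first term, there are $O(1)$ cubes of side $k_0$, and $f_R\preceq h$ on each $R^+$. By Lemma \ref{lem:conc}(ii) with $f'=0$ and by \eqref{eq:green}, the contribution is $\preceq\sqrt h\|\phi\|_{\ell^2}\preceq\sqrt h\,\ell^{(2-d/2)_+}$. By Lemma \ref{lem:conc}(i), the last term contributes $\preceq\ell^2\sqrt h/s$.

By Lemma \ref{lem:conc}(ii), the term of index $k$ contributes
\[
\preceq\frac{\sqrt h}s\,k\sum_{R\text{ of side }k}\|\phi\|_{\ell^2(R)}.
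\]
In this sum, the $O(1)$ cubes within distance $k$ of $z'$ give $\preceq k^{(2-d/2)_+}\le k$. The others give
\[
\preceq k^{-d/2}\sum_{y\in Q(z,\ell)}(1+|y-z'|)^{2-d}\lesssim k^{-d/2}\ell^2.
\]
Since $d\ge2$, each of the $O(\Lambda)$ values of $k$ contributes $\preceq\ell^2\sqrt h/s$.
\end{proof}

\section{Fluctuations of the boundary: proof of Theorems \ref{thm:shape} and \ref{thm:odo}}\label{sec:shape}

\subsection{Comparison with the profile}

Theorem \ref{thm:odo} follows from \eqref{eq:Usize} and the next proposition.

\begin{proposition}\label{prop:compare}
W.o.p., $|u-U|\preceq1+U^{3/4}$ on $\Z^d$.
\end{proposition}

\begin{proof}
The idea is that $u$ cannot touch a barrier whose margin exceeds the error in Proposition \ref{prop:noise}. Let $A=\Lambda^K$, where $K$ will be chosen at the end, and set
\[
B=(A\Lambda^3)^4,\qquad U^\pm=U\pm AU^\beta.
\]

\emph{Step 1: the barriers.} At a site where $U\ge B$, we have $AU^\beta\le U/\Lambda^3$, and
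\[
\sqrt{U^\pm}=\sqrt U\pm\tfrac12AU^{\beta-1/2}+O(A^2).
\]
Both $A^2$ and $|e|$ are negligible there compared with $AU^{3/4}/(\Lambda\rho)^2$, since $\rho^2\lesssim\sqrt U$. Lemmas \ref{lem:U} and \ref{lem:beta} give, on $\{U\ge B\}$,
\begin{equation}\label{eq:barrier}
\Delta U^++n\delta_0\le\kappa\sqrt{U^+}-\mu,\qquad\Delta U^-+n\delta_0\ge\kappa\sqrt{U^-}+\mu,\qquad\mu=\frac{cAU^{3/4}}{\Lambda^2\rho^2}.
\end{equation}
On $\{U<B\}$ we have $|x|\ge ar/2$, and the same lemmas give
\begin{equation}\label{eq:barrier2}
\Delta U^+\le\kappa\sqrt B+CAB^{1/4}\le2\kappa\sqrt B.
\end{equation}

\emph{Step 2: a touching criterion.} Let $(x,s,h)$ be regular. Suppose that $V\ge0$, that $V(x)=0$, and that on $Q(x,s)$,
\begin{equation}\label{eq:touch}
\Delta V(y)\le\frac{V(y)}{s^2}-\frac{cA\sqrt h}{\Lambda^2s}\pm E_y,
\end{equation}
with a fixed sign. Let $\phi=g^{1/s^2}_{x,s}(x,\cdot)$. Since $V\ge0$ on the boundary of the cube,
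\[
0=V(x)\ge\sum_y\phi(y)\big(s^{-2}V-\Delta V\big)(y)\ge\frac{c'A\sqrt h\,s}{\Lambda^2}-\Big|\sum_y\phi(y)E_y\Big|.
\]
By Proposition \ref{prop:noise}, the last term is at most $\Lambda^C\sqrt h\,s$, where $C$ does not depend on $K$. We fix $K>C+2$. Then \eqref{eq:touch} is impossible for large $n$.

\emph{Step 3: the upper bound.} Suppose that $M=\max(u-U^+)$ is at least $16B$, and let $x$ be a point where it is attained. Then $x\in Q(0,n^3)$ and $M\le n\Lambda^4$. Let $V=U^++M-u$, so that $V\ge0$ and $V(x)=0$.

If $|x|\le B$, then $\mu(x)\ge n^{2/3}$, while $\sqrt{U^+(x)}$ and $|H_x(u)|$ are $\preceq\sqrt n$. By \eqref{eq:main} and \eqref{eq:barrier}, $\Delta V(x)<0$. This is impossible at a minimum.

If $|x|>B$, let $h=C_1(U(x)+M)$ and $s=\lfloor c_1\min(|x|,h^{1/4})\rfloor$, with $C_1$ a large constant and then $c_1$ a small one. By \eqref{eq:slow}, $(x,s,h)$ is regular, and $U^++M\asymp h$ on $Q(x,s)$. Also $s\gtrsim B^{1/4}\ge A$. We claim that on $Q(x,s)$,
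\[
\Delta U^+\le\kappa\sqrt{U^++M}-\frac{cA\sqrt h}{\Lambda^2s}.
\]
At a site where $U\le M$, \eqref{eq:barrier} or \eqref{eq:barrier2} gives this with the larger margin $c\sqrt h$. At a site where $U>M$, we have $U\asymp h$ and $\rho\lesssim s\le h^{1/4}$. There $\mu\gtrsim A\sqrt h/(\Lambda^2s)$, and \eqref{eq:barrier} applies. This proves the claim. For small $c_1$, we also have
\[
\kappa\big(\sqrt{U^++M}-\sqrt u\big)\le\frac{\kappa V}{\sqrt{U^++M}}\le\frac V{s^2}.
\]
Since $\Delta u=\kappa\sqrt u+E$ away from the origin, $V$ satisfies \eqref{eq:touch}, a contradiction. Hence $u\le U^++16B$.

\emph{Step 4: the lower bound.} Suppose that $M=\max(U^--u)$ is at least $C_2B$, with $C_2$ a large constant, and let $x$ be a point where it is attained. Then $U(x)\ge C_2B$. Let $V=u-U^-+M$. The case $|x|\le B$ is excluded as in Step 3. Otherwise, take $h=C_1U(x)$ and define $s$ as before. By \eqref{eq:slow}, $U\asymp h$ and $U\ge B$ on $Q(x,10s)$. By Step 3, $(x,s,h)$ is regular. On $Q(x,s)$ we again have $\mu\gtrsim A\sqrt h/(\Lambda^2s)$. Moreover $u\le U^-+V$, so $\kappa(\sqrt u-\sqrt{U^-})\le V/s^2$. The second inequality of \eqref{eq:barrier} now yields \eqref{eq:touch}, a contradiction. Hence $u\ge U^--C_2B$.
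\end{proof}

\subsection{Where the odometer reaches zero}

By Proposition \ref{prop:compare} and \eqref{eq:Usize}, w.o.p. $u>0$ on $\{|x|\le ar-\Lambda^C\}$ for some $C$. Moreover $u\le h_0$ on $\{|x|\ge ar\}$, where $h_0$ is a fixed power of $\Lambda$. The coupling gives no information at such low heights. We use instead that pairs are lost at a positive rate whenever new sites are reached.

\begin{lemma}\label{lem:extinct}
W.o.p., $u(x)=0$ for all $|x|\ge ar+h_0\Lambda^6$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:apriori}, it suffices to treat one such $x$, with a bound uniform in $x$, and to take a union bound over $Q(0,n^3)$. Let $L=h_0\Lambda^4$ and $\phi(y)=e^{-|y-x|/L}$, and set
\[
S=\sum_{|y|\ge ar}\phi(y)\one_{\{u(y)>0\}}.
\]
We have $|\Delta\phi|\lesssim\phi/L$, and a firing at $y$ changes $\sum\phi\pi_t$ by $O(\phi(y))$. Each site counted in $S$ is empty the first time one of its neighbors fires. The second term in \eqref{eq:drift} thus adds up to at least $p(1-p)S$ over the whole process. The sum $\sum\phi\pi_t$ starts at $n\phi(0)$ and ends at $0$. Applying \eqref{eq:azuma} to its martingale part with $\lambda=1/(h_0\Lambda)$, we obtain with probability at least $1-e^{-\Lambda^2}$ that
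\[
p(1-p)S\le n\phi(0)+\frac C{h_0\Lambda}\sum_y\phi(y)u(y)+h_0\Lambda^3.
\]
For $|y|<ar$ we have $\phi(y)\le e^{-\Lambda^2}$. Hence $n\phi(0)\le1$ and $\sum\phi u\le h_0S+1$. It follows that $S\lesssim h_0\Lambda^3$.

The cluster is connected and contains the origin. If $u(x)>0$, it has at least $L$ sites within distance $L$ of $x$. Then $S\gtrsim L=h_0\Lambda^4$, which is a contradiction.
\end{proof}

Since $R_n^-\le R_n^++1$, we have proved the first assertion of Theorem \ref{thm:shape}.

\subsection{The lower bound on the fluctuations}

Let $L=\lfloor c\log n\rfloor$, with $c>0$ small enough that $p^{2L}\ge r^{-1/4}$. Consider integers $k\in[ar/2,2ar]$ and $j\in[0,\sqrt r]$. Call $(k,j)$ \emph{straight} if, at each site $(k+i)e_1+je_2$ with $0\le i<L$, the first instruction sends both particles in the direction $e_1$. For fixed $k$, these events are independent and have probability $p^{2L}$. So w.o.p., for every $k$ there is a $j$ such that $(k,j)$ is straight.

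Take $k=\lfloor R_n^--1/a\rfloor-1$, which w.o.p. lies in the above range, and take such a $j$. Then $|ke_1+je_2|\le k+1/a<R_n^-$, so this site fires. The next site on the line receives a pair and must also fire, and so on up to $(k+L)e_1+je_2$. Therefore $R_n^+\ge R_n^-+L-C$. This completes the proof of Theorem \ref{thm:shape}.

\section{Gaussian fluctuations: proof of Theorem \ref{thm:clt}}\label{sec:clt}

In this section $d\in\{2,3\}$, $\psi$ is fixed, and $v=u-U$. We will show that $\sum\psi(x/r)v(x)$ is close to a weighted sum of the finitely dependent variables
\[
\zeta_x=Z_x(\lfloor U\rfloor).
\]
We first describe the weights.

\begin{lemma}\label{lem:phi}
Equation \eqref{eq:adj} has a unique continuous solution $\varphi=\varphi_\psi$. It is Lipschitz and satisfies $|\varphi(x)|\lesssim(a-|x|)_+^2$. For $0<|x|<a$, its third derivatives are $O(\min(|x|,a-|x|)^{-2})$.
\end{lemma}

\begin{proof}
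The potential $q=\kappa/(2\sqrt w)$, with $q(0)=0$, is continuous and non-negative in the open ball. The maximum principle gives uniqueness. By Lemma \ref{lem:w}(iii), $p\nabla^2\sqrt w\le\kappa/6$ for $0<|x|<a$, so $(q-p\nabla^2)\sqrt w\ge\kappa/3$ there. Also $\sqrt w\to\infty$ at the origin, and $(q-p\nabla^2)(a^2-|x|^2)\ge1$. The solutions of the Dirichlet problems in smaller concentric balls are therefore $O(\min(\sqrt w,1))$. Interior estimates let us pass to a limit $\varphi$ with the same bound.

It follows that $\nabla^2\varphi$ is bounded in the open ball, so $\varphi$ is Lipschitz near $0$. Let $\theta=\min(|x|,a-|x|)$. By Lemma \ref{lem:w}, the derivatives of $q$ of order $k\le2$ are $O(q\theta^{-k})$, and $q\theta^2$ is bounded. We use the interior Schauder estimates \cite[Chapter 6]{GT} in the ball of radius $\theta/2$ about $x$. Near the sphere, they show that the first derivatives of $\varphi$ are $O(\theta)$ and the third are $O(\theta^{-1})$. Near the origin, applied to $\varphi-\varphi(x)$, they show that the third derivatives are $O(\theta^{-2})$.
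\end{proof}

We set $\varphi_n(x)=\varphi(x/r)$ and add this function to the family $\Phi$ of Lemma \ref{lem:conc}.

\subsection{A finer coupling}

The next lemma replaces the small scales of the chaining.

\begin{lemma}\label{lem:mart}
W.o.p., the following holds for all dyadic cubes $R\subset Q(0,n)$, all $f\in\A$ and all integers $h,t\in[1,n^2]$. If $h\le f\le u\le f+t$ on $R^+$, then
\[
\Big|\sum_{y\in R}\varphi_n(y)\big(Z_y(u)-Z_y(f)\big)\Big|\preceq\max_R|\varphi_n|\Big(\sqrt{t|R|}+|R|\Big(1+\frac t{\sqrt h}\Big)\Big).
\]
\end{lemma}

\begin{proof}
By a union bound, we may fix $R,f,h,t$ with $f\ge h$ on $R^+$. We normalize so that $\max_R|\varphi_n|=1$. By \eqref{eq:mean}, the difference of the terms $m_y$ is $O(1+t/\sqrt h)$ at each site. It remains to treat $H_y$.

Let $\epsilon_y$ be the sign of $N_y(f)$, equal to $1$ if $N_y(f)=0$, and let $D_y=N_y(u)-N_y(f)$. Then
\[
H_y(u)-H_y(f)=\Big[\tfrac12\epsilon_yD_y-\xi_y(u)+\xi_y(f)\Big]+\Theta_y,\qquad0\le\Theta_y\le|D_y|\one_{\{|N_y(f)|\le|D_y|\}}.
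\]
By Lemma \ref{lem:conc}(i), $|D_y|\le C\Lambda\sqrt t$. By the Berry--Esseen theorem, the event $\{|N_y(f)|\le C\Lambda\sqrt t\}$ has probability $O(\Lambda\sqrt{t/h})$. These events are independent within each class modulo $3\Z^d$. By Chernoff's bound, w.o.p. the number of those that occur in $R$ is $\preceq1+|R|\sqrt{t/h}$. Hence $\sum_R\Theta_y\preceq\sqrt t+|R|t/\sqrt h$.

For the bracket, we condition on the instructions $(X^x_k,Y^x_k)$ with $x\in R^+$ and $k\le f(x)$. They determine the signs $\epsilon_y$, $y\in R$. For $x\in R^+$ and $f(x)<k\le f(x)+t$, set
\[
\eta^x_k=\sum_{y\in R,\ y\sim x}\varphi_n(y)\Big(\frac{\epsilon_y-1}2\one_{\{X^x_k=y\}}-\frac{\epsilon_y+1}2\one_{\{Y^x_k=y\}}+p\Big).
\]
Now run the process, and add $\eta^x_k$ to a running sum whenever the instruction $(x,k)$ of this range is used. The choice of the next instruction depends only on those already used. An instruction of this range is therefore still uniform when it is used, given the conditioning and the past. Thus the running sum is a martingale with bounded increments, of which at most $t|R^+|$ can be non-zero. By \eqref{eq:azuma}, w.o.p. it remains $\preceq\sqrt{t|R|}$ in absolute value. When $f\le u\le f+t$ on $R^+$, its final value is the sum over $R$ of $\varphi_n(y)$ times the bracket.
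\end{proof}

Fix a small $c_2>0$. Let $\mathcal W$ be the family of maximal dyadic cubes $R$ whose side is at most $c_2\min_R\rho$ and which contain a site with $\rho\ge r^{1/10}$. These cubes are disjoint and cover $\{\rho\ge r^{1/10}\}$. On a cube of $\mathcal W$ of side $s$, we have $\rho\asymp s$.

\begin{proposition}\label{prop:fine}
W.o.p., for every $R_0\in\mathcal W$ of side $s$,
\[
\Big|\sum_{y\in R_0}\varphi_n(y)\big(Z_y(u)-\zeta_y\big)\Big|\preceq s^{d/2-1/8}\max_{R_0}|\varphi_n|\,\max_{R_0}\sqrt U.
\]
\end{proposition}

\begin{proof}
We repeat the chaining, now with affine approximations of $v$. Normalize so that $\max_{R_0}|\varphi_n|=1$. Pick $x\in R_0$ and let $h=CU(x)$. By \eqref{eq:slow} and Proposition \ref{prop:compare}, for small $c_2$ the triple $(x,9s,h)$ is regular. On $Q(x,10s)$ we have $u\asymp U\asymp h$ and $|v|\preceq h^{3/4}\le h/s$. On the same cube,
\[
\Delta v=E+\kappa(\sqrt u-\sqrt U)-e,
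\]
and the last two terms are $\preceq\sqrt h/s$ in absolute value. By Proposition \ref{prop:noise}, Lemma \ref{lem:affine} applies to $v$ with $b(\ell)=\Lambda^C\sqrt h(\ell^{-d/2}+s^{-1})$. Recall that $\sqrt h\le h/s^2$. For each dyadic cube $R\subset R_0$ of side $k$, we obtain $f_R\in\A$ with
\[
\max_{R^+}|u-f_R|\le t_k,\qquad t_k=\Lambda^Ch\big(k^{2-d/2}s^{-2}+k^2s^{-3}\big).
\]
We may take $f_{R_0}=\lfloor U\rfloor$. Let $k_*\asymp\sqrt s$ be a power of $2$. For the cubes of side $k_*$, we lower the affine function by a constant and enlarge $C$, so that $f_R\le u\le f_R+t_{k_*}$ on $R^+$. Since $t_{k_*}=o(h)$, we still have $f_R\gtrsim h$ there.

We decompose $Z_y(u)-\zeta_y$ as in \eqref{eq:chain}, using only the sides $k_*\le k\le s$. By Lemma \ref{lem:conc}(ii), the step from side $k$ to side $2k$ contributes
\[
\preceq(s/k)^dk^{d/2}\sqrt{t_k}\preceq\sqrt h\,s^{d/2}\big(s^{d/2-1}k^{1-3d/4}+s^{(d-3)/2}k^{1-d/2}\big).
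\]
For $k\gtrsim\sqrt s$, the last factor is $O(s^{-1/4})$ if $d=2$ and $O(s^{-1/8})$ if $d=3$.

For the step from $u$ to the cubes of side $k_*$, we use Lemma \ref{lem:mart}. Its first term gives the bound above with $k=k_*$. Since $t_{k_*}\ge\sqrt h$, its second term gives
\[
\preceq\frac{s^dt_{k_*}}{\sqrt h}\preceq\sqrt h\,s^{d/2}\big(s^{d/4-1}+s^{d/2-2}\big)\lesssim\sqrt h\,s^{d/2-1/4}.\qedhere
\]
\end{proof}

\subsection{Linearization}

\begin{proposition}\label{prop:linear}
W.o.p.,
\[
\Big|r^{-2}\sum_x\psi(x/r)v(x)+\sum_x\varphi_n(x)\zeta_x\Big|\preceq r^{2+d/2-1/8}.
\]
\end{proposition}

\begin{proof}
We test the equation for $v$ against $\varphi_n$. Note that $r^d\le r^{2+d/2-1/2}$ because $d\le3$. Let $q_n=\kappa/(2\sqrt W)$ for $0<|x|<ar$, and $q_n=0$ elsewhere.

By Lemma \ref{lem:phi}, for $|x|\le2ar$,
\[
\Delta\varphi_n-q_n\varphi_n=-r^{-2}\psi(x/r)+O(r^{-1}\rho^{-2}).
\]
Indeed, we use Taylor's formula when $\rho$ is large, and the Lipschitz bound when $\rho$ is bounded. By Theorem \ref{thm:shape}, $v$ vanishes for $|x|>2ar$. By Proposition \ref{prop:compare} and \eqref{eq:Usize}, $\sum|v|r^{-1}\rho^{-2}\preceq r^d$. After a summation by parts, it is thus enough to prove that
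\begin{equation}\label{eq:rest}
\Big|\sum_x\varphi_n(\Delta v-q_nv-\zeta)\Big|\preceq r^{2+d/2-1/8}.
\end{equation}
By \eqref{eq:main}, $\Delta v=H(u)-\kappa\sqrt U-e$ on all of $\Z^d$.

First consider the sites with $|x|<ar$ that are not covered by $\mathcal W$. They satisfy $\rho<r^{1/10}$. Near the origin, each term of \eqref{eq:rest} is $\preceq\sqrt U$, and their sum is $\preceq r^{5/4+d/2}$. Near the sphere, $|\varphi_n|\lesssim(\rho/r)^2$ and $|q_n\varphi_n|\lesssim r^{-2}$. Each term there is $\preceq r^{-2}\rho^4$, and their sum is $\preceq r^d$.

On the cubes of $\mathcal W$, we write
\[
\Delta v-q_nv-\zeta=\big[Z(u)-\zeta\big]+\big[m(u)-\kappa\sqrt u\big]+\big[\kappa(\sqrt u-\sqrt U)-q_nv\big]-e.
\]
Here $u\asymp U$. By \eqref{eq:mean}, the second bracket is $O(1+|\Delta u|/\sqrt U)$, hence $\preceq1$. By \eqref{eq:Usize}, the third is $O(v^2U^{-3/2}+|v|U^{-1/2}\rho^{-2})$. Together with $e$, these terms are $\preceq1+\sqrt U/\rho^2$ at each site, and their sum is $\preceq r^d$.

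It remains to sum the bound of Proposition \ref{prop:fine}. Among the cubes of side $s$, those contained in $\{|x|\ge ar/4\}$ number $O((r/s)^{d-1})$. They satisfy $\sqrt U\asymp s^2$ and $|\varphi_n|\lesssim(s/r)^2$, so they contribute $\preceq r^{d-3}s^{5-d/2-1/8}$. There are $O(1)$ other cubes of side $s$. They satisfy $\sqrt U\preceq r^{1+d/2}s^{1-d/2}$ and contribute $\preceq r^{1+d/2}s^{7/8}$. Both bounds are $O(r^{2+d/2-1/8})$, and $s$ takes $O(\Lambda)$ values. This proves \eqref{eq:rest}.
\end{proof}

\subsection{Convergence of the coupled sum}

\begin{lemma}\label{lem:gauss}
The sum $r^{-2-d/2}\sum_x\varphi_n(x)\zeta_x$ converges in distribution to $\mathcal N(0,\sigma^2\int\varphi^2w)$.
\end{lemma}

\begin{proof}
We first compute the variance. The variables $\zeta_x$ and $\zeta_{x'}$ are independent unless $x$ and $x'$ have a common neighbor. Moreover, $\E|\zeta_x|^k\lesssim(1+U(x))^{k/2}$ for $k\le4$. Let $x/r$ tend to a point $y$ with $0<|y|<a$. Then the family $(N_{x+z}(\lfloor U\rfloor),\xi_{x+z}(\lfloor U\rfloor))_{|z|\le2}$, divided by $r^2\sqrt{w(y)}$, converges with its moments to a centered Gaussian family $(N_z,\xi_z)$.

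Exchanging oil and water shows that $(N_z)$ and $(\xi_z)$ are uncorrelated, hence independent. The contributions of one instruction to the various $\xi_z$ add up to zero, so $\sum_z\operatorname{Cov}(\xi_0,\xi_z)=0$. We have $\operatorname{Var}N_0=2(1-p)$, and for $z\ne0$, each common neighbor of $0$ and $z$ contributes $-2p^2$ to $\operatorname{Cov}(N_0,N_z)$. The $2d$ sites $\pm2e_i$ have one neighbor in common with $0$, and the $2d(d-1)$ sites $\pm e_i\pm e_j$, $i<j$, have two. Since $\gamma$ is even, \eqref{eq:sigma} gives
\[
r^{-4}\sum_z\operatorname{Cov}(\zeta_x,\zeta_{x+z})\longrightarrow\sigma^2w(y).
\]
By \eqref{eq:Usize} and dominated convergence, the variance of the normalized sum tends to $\sigma^2\int\varphi^2w$. If this limit is zero, we are done.

Otherwise, we use the following result \cite[Section 3.2]{Ross}. Consider centered variables $T_i$ with a dependency graph of bounded degree, whose sum has variance $S^2$. The Wasserstein distance between $S^{-1}\sum T_i$ and $\mathcal N(0,1)$ is then
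\[
O\Big(S^{-3}\sum\E|T_i|^3+S^{-2}\Big(\sum\E T_i^4\Big)^{1/2}\Big).
\]
We take $T_x=\varphi_n(x)\zeta_x$, so that $S^2\asymp r^{4+d}$. Since $w^2$ is integrable for $d\le3$, the two sums of moments are $O(r^{6+d})$ and $O(r^{8+d})$. The distance is therefore $O(r^{-d/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt}]
By Proposition \ref{prop:linear} and Lemma \ref{lem:gauss}, $r^{-4-d/2}\sum\psi(x/r)v(x)$ converges in distribution to $\mathcal N(0,\sigma^2\int\varphi^2w)$. It remains to check the centering. By \eqref{eq:Usize}, $\sum_{x\ne0}|U-W|\preceq n$. Outside a bounded neighborhood of the origin, the value of $\psi(\cdot/r)W$ at a site differs from its integral over the unit cube centered there by $O((1+U)/\rho^2)$, by the midpoint rule. Summed over the cubes that meet the support of $W$, these errors are $\preceq n$. The neighborhood of the origin also contributes $\preceq n$. Hence
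\[
\Big|\sum_x\psi(x/r)U(x)-r^{4+d}\int\psi w\Big|\preceq r^{d+2},
\]
which is $o(r^{4+d/2})$ for $d\le3$.
\end{proof}

\end{document}
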